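\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Ly}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vep}{\epsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sms}{\mathrm{ss}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{Hyp}[prop]{Assumptions}
\theoremstyle{remark}
\newtheorem{Rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{Dyson's singularity for random wires of arbitrary width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
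We consider block Jacobi matrices with iid blocks, which model disordered quantum wires with several channels. Physicists have predicted that, when a Lyapunov exponent vanishes, the integrated density of states has Dyson's $(\log\vep)^{-2}$ singularity, whatever the width and the symmetry class. We prove this at any disorder strength and identify the constant. More generally, at every energy of every such wire, the number of states in a window of size $\vep$ is either of order $(\log \vep)^{-2}$ or at most a power of $\vep$. For chiral wires we also obtain the even--odd effect, the scaling function near each transition, and the linear vanishing of the Griffiths exponent.
\newline
\noindent\emph{AMS subject classification (2010 MSC):} 82B44, 60B20, 47B80, 37H15.
\end{abstract}

\section{Introduction}

In 1953 Dyson \cite{Dyson} solved a chain with random couplings and found an accumulation of states at the centre of the spectrum: a window of size $\vep$ contains a fraction of order $(\log\vep)^{-2}$ of them. This singularity is now regarded as the signature of a disordered topological phase transition in one dimension. Physical wires have many channels, and their transfer matrices do not commute. This paper shows that the singularity is the same for them.

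Let $\K$ be the field of real numbers, complex numbers or quaternions, and let $W\geqslant1$. Let $(B_n,V_n)_{n\in\Z}$ be iid pairs of $W\times W$ matrices over $\K$, with $B_n$ invertible and $V_n=V_n^*$. The wire is the operator
\begin{equation}\label{eq:H}
(Hf)_n=B_{n+1}^*f_{n+1}+V_nf_n+B_nf_{n-1},\qquad f_n\in\K^W .
\end{equation}
Let $\rho$ be its density of states per layer, that is, the weak limit of $1/n$ times the mean eigenvalue counting measure on $n$ consecutive layers. We study
\[
N_H(\vep)=\rho([-\vep,\vep])\qquad\text{as }\vep\to0,\qquad\text{and we set }\Gamma=\log(1/\vep).
\]
Any other energy is brought to $0$ by shifting $V_n$. The equation $Hf=0$ is solved by the iid transfer matrices
\begin{equation}\label{eq:T}
T_n=\begin{pmatrix}-V_n(B_n^*)^{-1}&-B_n\\ (B_n^*)^{-1}&0\end{pmatrix}.
\end{equation}
We write $s_1\geqslant s_2\geqslant\cdots$ for singular values. The Lyapunov exponents are $\gamma_j=\lim_n \frac1n\E[\log s_j(T_n\cdots T_1)]$. Dimensions and multiplicities are counted over $\K$.

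\subsection{General conjecture and known results}

A Lyapunov exponent can vanish at zero energy in the three chiral symmetry classes, and in the superconducting classes D and DIII. Brouwer, Mudry, Simons, Altland, Furusaki, Gruzberg and Titov studied such wires through Fokker--Planck equations, which describe a weak disorder limit \cite{BMSA,BMF,BFGM,TBFM}. Motrunich, Damle and Huse \cite{MDH} used strong disorder renormalization. Gruzberg, Read and Vishveshwara \cite{GRV} argued that the critical behaviour is the same in all five classes. These works lead to the following picture.

\begin{conj}\label{conj}
Consider a wire of any width, in any of these classes, with non-degenerate disorder.
\begin{enumerate}
\item If a Lyapunov exponent vanishes, then $N_H(\vep)\sim C\,\Gamma^{-2}$ for some $C>0$.
\item Otherwise $N_H(\vep)$ decays at least as a power of $\vep$. Near a transition, the power (the Griffiths exponent) is proportional to the distance to the transition.
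\item A chiral wire without dimerization is in the first case if $W$ is odd, and in the second if $W$ is even.
\end{enumerate}
\end{conj}

The rigorous results that we know of concern a single channel. Kotowski and Vir\'ag \cite{KV} proved item~1 for scalar hopping chains, allowing dependent weights. De Moor, Sadel and Schulz-Baldes \cite{DSS}, after Dorsch and Schulz-Baldes \cite{DS}, obtained bounds corresponding to items~1 and~2 when consecutive cells are coupled by a hopping of rank one. There the zero-energy transfer matrices reduce to commuting $2\times2$ matrices. The related problem for the Lyapunov exponent of $2\times2$ matrices is treated in \cite{GG,Collin,DSS2,CGGH}.

For general strips, Craig and Simon \cite{CS} proved the bound $O(1/\Gamma)$. H\"older continuity is known under irreducibility and contraction hypotheses (see \cite{KLS}), which fail at the energies of Conjecture~\ref{conj}. For chiral strips, the role of vanishing exponents in topology and localization is established in \cite{GS,Shapiro}. To our knowledge, item~1 was open for wires of width $W\geqslant 2$ with non-commuting transfer matrices.

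\subsection{Assumptions and main results}

\begin{Hyp}\label{hyp}
There is $\delta>0$ such that $\|B_1\|$, $\|B_1^{-1}\|$ and $\|V_1\|$ have a finite moment of order~$\delta$. For a general iid sequence $(T_n)$ of invertible matrices, we assume the same of $\|T_1\|$ and $\|T_1^{-1}\|$.
\end{Hyp}

No density and no symmetry is required. Call $T=(T_n)$ \emph{completely reducible} if the space is a direct sum of minimal subspaces invariant under the support of $T_1$. An irreducible sequence is an example. In general, $T_n$ is block triangular in a basis adapted to a maximal chain of invariant subspaces. Its block diagonal part $T_n^{\sms}$ is completely reducible, and it is classical that it has the same Lyapunov exponents (see \cite{FK}). If $T$ is completely reducible we take $T^{\sms}=T$. Define
\begin{equation}\label{eq:Sigma}
\Sigma^2=\Sigma^2(T)=\lim_{n\to\infty}\frac1n\sum_{j\,:\,\gamma_j=0}\E\Big[\big(\log s_j(T^{\sms}_n\cdots T^{\sms}_1)\big)^2\Big].
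\end{equation}
The limit exists by Lemma~\ref{lem:variance}. It is zero if no exponent vanishes. We also set $\omega(\Gamma)=\sqrt{\log\Gamma/\Gamma}$.

\begin{theorem}\label{th:wire}
Under Assumptions~\ref{hyp}, the following holds for $N=N_H$ as $\vep\to0$.
\begin{enumerate}
\item If $\Sigma^2=0$, then $N(\vep)\leqslant C\vep^a$ for some $a,C>0$.
\item If $\Sigma^2>0$, then $c\,\Gamma^{-2}\leqslant N(\vep)\leqslant C\,\Gamma^{-2}$ for some $c,C>0$. If moreover $T$ is completely reducible, then
\begin{equation}\label{eq:main}
N(\vep)=\frac{\Sigma^2}{2\,\Gamma^2}\,\big(1+O(\omega(\Gamma))\big).
\end{equation}
\item If some $\gamma_j$ vanishes, and if some finite product of matrices in the support of $T_1$ has no eigenvalue of modulus one, then $\Sigma^2>0$.
\end{enumerate}
\end{theorem}

The condition in item~3 says that at least one periodic realization of the wire has a gap at zero energy. It gives a precise meaning to ``non-degenerate'' in Conjecture~\ref{conj}.

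Our second result describes the neighbourhood of a transition. A chiral wire with dimerization $\mu\in\R$ is an operator
\begin{equation}\label{eq:chiral}
\begin{pmatrix}0&D_\mu^*\\D_\mu&0\end{pmatrix},\qquad (D_\mu f)_n=A_nf_n-e^{\mu}B_nf_{n-1}.
\end{equation}
Here $(A_n,B_n)$ are iid pairs of invertible $W\times W$ matrices, and $\|A_1^{\pm1}\|$, $\|B_1^{\pm1}\|$ have a finite moment of some positive order. The eigenvalues are plus or minus the singular values of $D_\mu$. Let $N_\mu(\vep)$ be the number per cell of singular values in $[0,\vep]$. Set
\[
\Phi_\sigma(b,\Gamma)=\frac{b^2}{2\sigma^2\sinh^2(b\Gamma/\sigma^2)},\qquad \Phi_\sigma(0,\Gamma)=\frac{\sigma^2}{2\Gamma^2}.
\]

\begin{theorem}\label{th:chiral}
Suppose that $T_n=A_n^{-1}B_n$ is completely reducible, that $\gamma$ is a simple Lyapunov exponent of $T$, and that $\sigma^2:=\Sigma^2(e^{-\gamma}T)>0$. Put $b=\mu+\gamma$ and $N=N_\mu$.
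\begin{enumerate}
\item For every $x>0$, uniformly in $|b|\,\Gamma\leqslant x$, as $\vep\to0$,
\begin{equation}\label{eq:crossover}
N(\vep)=\Phi_\sigma(b,\Gamma)\,\big(1+O(\omega(\Gamma))\big).
\end{equation}
\item There is $C$ such that, for every sufficiently small $b\neq0$,
\begin{equation}\label{eq:griffiths}
\limsup_{\vep\to0}\left|\frac{\log N(\vep)}{\log\vep}-\frac{2|b|}{\sigma^2}\right|\leqslant Cb^2 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{Rem}
\begin{enumerate}
\item If the support of $A_1^{-1}B_1$ has non-empty interior, Theorem~\ref{th:chiral} applies at each of the $W$ transitions. This is shown in Appendix~\ref{app}, together with item~3 of Conjecture~\ref{conj}.
\item For $W=1$ and $V=0$ one finds $\Sigma^2=2\operatorname{Var}(\log|B_1|)$. Then \eqref{eq:main} is the iid case of \cite{KV}, with an error term. The function $\Phi_\sigma$ is the one known from the exactly solvable continuum model with one channel \cite{BCGL}.
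\item Some questions are not settled here. We prove the linear vanishing of the Griffiths exponent only for the chiral family \eqref{eq:chiral}, and not in classes D and DIII. We do not identify that exponent far from a transition. Without complete reducibility, we do not know whether $\Gamma^2N_H(\vep)$ converges.
\end{enumerate}
\end{Rem}

\subsection{Strategy of the proof and structure of the paper}

Let $S$ be the shift, $(Sf)_n=f_{n-1}$, and consider the first order operator $D[T]=I-TS$, that is,
\[
(D[T]f)_n=f_n-T_nf_{n-1}.
\]
Section~\ref{sec:count} shows that $H$ and $D[T]$ have essentially the same number of small singular values. Theorem~\ref{th:wire} is thereby reduced to a statement about arbitrary products of random matrices.

\begin{theorem}\label{th:general}
Let $(T_n)$ be any iid sequence of invertible $d\times d$ matrices over $\K$ satisfying Assumptions~\ref{hyp}. Let $N(\vep)$ be the number per site of singular values of $D[T]$ in $[0,\vep]$. Then the three conclusions of Theorem~\ref{th:wire} hold.
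\end{theorem}

The key idea comes from Havret's work \cite{Havret} on the Derrida--Hilhorst expansion for $2\times2$ matrices. He writes a Lyapunov exponent as $\E[\log(1+\vep^2X_\vep)]$, where $X_\vep$ solves a fixed point equation and is dominated by a perpetuity. He then extracts its behaviour from the moment identities that this equation provides. When $d=1$, the same expression is the logarithmic determinant of $D[T]D[T]^*+\vep^2$, which is the quantity Dyson computed.

In Section~\ref{sec:X} we construct $X_\vep$ for Markov-dependent coefficients. In Section~\ref{sec:moments}, domination by the perpetuity handles a channel with non-zero drift. At or near zero drift, we replace the integer moments of \cite{Havret} by two moments of $\log X_\vep$, or by one small fractional moment. The second moment computation is that of Kingman for queues \cite{Kingman}, combined with Gordin's martingale decomposition \cite{Gordin}.

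Section~\ref{sec:decouple} splits the wire into such channels. A matrix perpetuity diagonalizes the transfer matrices, by a stationary change of basis with polynomial tails. A logarithmic singularity does not feel such a change of basis.

\section{Counting small singular values}\label{sec:count}

From now on all matrices are real. Viewing a matrix over $\K$ as a real matrix multiplies $N$, $\Sigma^2$ and all multiplicities by $\dim_\R\K$. It also preserves complete reducibility, because scalar multiples of a minimal invariant real subspace are again minimal and invariant.

For a square matrix $X$, let $\#(X,\vep)$ be the number of its singular values in $[0,\vep]$. It is the least codimension of a subspace on which $\|Xv\|>\vep\|v\|$ for all $v\neq0$. Hence a perturbation of rank $j$ changes it by at most $j$, and
\begin{equation}\label{eq:product}
\#(XY,\vep\vep')\leqslant\#(X,\vep)+\#(Y,\vep').
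\end{equation}

We consider random matrices indexed by $\Z$, made of square blocks of a fixed size. Those appearing in the same statement are jointly stationary. Such a matrix $F$ is \emph{admissible} if it has a finite deterministic bandwidth and its blocks have a finite moment of some positive order. It is \emph{tame} if it also has an admissible inverse.

Let $F^{(n)}$ be the restriction of an admissible $F$ to $\{1,\dots,n\}$. The mean counting measure of its singular values, divided by $n$, converges weakly to a measure $\nu_F$. For bounded blocks this follows from the method of moments. In general one first deletes the rows that contain a large block, which is a perturbation of small relative rank. We put $N_F(\vep)=\nu_F([0,\vep])$. This agrees with the notation $N_H$. Moreover $N_{F^*}=N_F$, and $N$ is additive over direct sums.

The next lemma is in the spirit of the calculus of spectral density functions \cite[Chapter 2]{Luck}.

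\begin{lem}\label{lem:count}
Let $F,F'$ be admissible and let $P,Q$ be tame.
\begin{enumerate}
\item $N_{FF'}(\vep\vep')\leqslant N_F(\vep)+N_{F'}(\vep')$.
\item There are $c,C>0$ such that $N_P(1/R)\leqslant CR^{-c}$ for all $R\geqslant1$.
\item If $F=PF'Q$, there are $c,C>0$, depending only on $P$ and $Q$, such that for all $R\geqslant1$ and $\vep>0$,
\begin{equation}\label{eq:equiv}
N_F(\vep)\leqslant N_{F'}(R\vep)+CR^{-c},\qquad N_{F'}(\vep)\leqslant N_F(R\vep)+CR^{-c}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $(FF')^{(n)}-F^{(n)}F'^{(n)}$ has bounded rank. So \eqref{eq:product} gives item~1 at continuity points, and right continuity extends it to all points.

For item~2, suppose that the blocks of $P^{-1}$ vanish at distance more than $r$ from the diagonal. In $(P^{-1})^{(n)}$, replace by zero every row of blocks that contains a block of norm larger than $R/(4r+2)$. The resulting matrix $Y$ has norm at most $R/2$. By Markov's inequality, the expected rank of $YP^{(n)}-I$ is at most $CnR^{-c}+O(1)$. On the kernel of $YP^{(n)}-I$ we have $\|P^{(n)}v\|\geqslant2\|v\|/R$. This proves item~2.

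For item~3, apply items~1 and~2 to the factorization $\vep=R^{-1/2}\cdot R\vep\cdot R^{-1/2}$, first for $F=PF'Q$ and then for $F'=P^{-1}FQ^{-1}$.
\end{proof}

We write $F\approx F'$ when \eqref{eq:equiv} holds.

\begin{lem}\label{lem:stable}
Each of the estimates $N(\vep)=O(\vep^a)$ for some $a>0$, $N(\vep)\asymp\Gamma^{-2}$, \eqref{eq:main}, \eqref{eq:crossover} and \eqref{eq:griffiths} is preserved under $\approx$, and under the addition of a term $O(\vep^a)$. For the last two estimates, the constants in these operations are assumed not to depend on $b$.
\end{lem}

\begin{proof}
For the first estimate take $R=\vep^{-1/2}$. For the next three take $R=\Gamma^{3/c}$. The additive error is then $O(\Gamma^{-3})$, and $\Gamma$ is shifted by $O(\log\Gamma)$. Since $\Gamma^2\Phi_\sigma(b,\Gamma)$ is a smooth positive function of $b\Gamma$, the shift produces a factor $1+O(\log\Gamma/\Gamma)$.

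For \eqref{eq:griffiths} take $R=\vep^{-\eta}$ with $\eta=4|b|/(c\sigma^2)$. For small $b$, the errors $O(\vep^{4|b|/\sigma^2})$ and $O(\vep^{a/2})$ are negligible. Replacing $\vep$ by $\vep^{1\pm\eta}$ changes the exponent by $O(b^2)$.
\end{proof}

\begin{lem}\label{lem:reduce}
\begin{enumerate}
\item For $H$ and $T$ as in \eqref{eq:H} and \eqref{eq:T}, one has $H\oplus I\approx D[T]$.
\item If $(\xi_n)$ is real and stationary with an exponential moment, then $D[e^{\xi}]\approx D[e^{-\xi}]$.
\item If $T$ is block upper triangular with $r$ diagonal blocks and block diagonal part $T^{\sms}$, there are $m,c,C>0$ such that, for $\vep<1$,
\[
N_{D[T]}(\vep)\geqslant \tfrac1r N_{D[T^{\sms}]}(\vep),\qquad N_{D[T]}(\vep^m)\leqslant N_{D[T^{\sms}]}(\vep)+C\vep^c .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Define
\[
Q(f,f')_n=(B_{n+1}^*f_{n+1},\,f_n+f'_n),\qquad P(f,f')_n=(f_n+B_nf'_{n-1},\,f'_n).
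\]
Both maps are tame, and substitution gives $D[T]\,Q=P\,(H\oplus I)$. This is item~1. Item~2 follows from the identity $D[e^\xi]^*=-S^{-1}e^{\xi}D[e^{-\xi}]$.

For item~3 it is enough, by induction, to treat two blocks. In that case
\[
D[T]=\begin{pmatrix}D_1&J\\0&D_2\end{pmatrix}
=\begin{pmatrix}I&0\\0&D_2\end{pmatrix}\begin{pmatrix}I&J\\0&I\end{pmatrix}\begin{pmatrix}D_1&0\\0&I\end{pmatrix},
\]
and the middle factor is tame. Lemma~\ref{lem:count} gives $N_{D[T]}(\vep^3)\leqslant N_{D_1}(\vep)+N_{D_2}(\vep)+C\vep^c$. Testing $D[T]^{(n)}$ on vectors $(v,0)$, and its adjoint on vectors $(0,v)$, gives $N_{D[T]}\geqslant\max(N_{D_1},N_{D_2})$.
\end{proof}

\section{Existence and first properties of the invariant variable}\label{sec:X}

The scalar sequences produced by a wire are not independent. The following definition records what we need from them.

\begin{defi}\label{def:channel}
Let $(\xi_n,k_n)_{n\in\Z}$ be stationary and adapted to a filtration $(\F_n)$. Here $\xi_n$ is real, $\E[e^{s_0|\xi_1|}]<\infty$ for some $s_0>0$, and $k_n$ lies in a compact metric space $K$. We call $\xi$ a \emph{channel} if there are analytic maps $s\mapsto\Lambda(s)\in\R$ and $s\mapsto\varphi_s\in C(K)$, defined near $0$, with $\Lambda(0)=0$, $\varphi_0=1$ and
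\begin{equation}\label{eq:eigen}
\E\big[e^{s\xi_n}\varphi_s(k_n)\,\big|\,\F_{n-1}\big]=e^{\Lambda(s)}\varphi_s(k_{n-1}).
\end{equation}
Its \emph{drift} is $\gamma=\Lambda'(0)$ and its \emph{variance} is $\sigma^2=\Lambda''(0)$.
\end{defi}

If $\xi$ is a channel, so is $\pm\xi+b$, with the same variance. For small $s$ we have $1/2\leqslant\varphi_s\leqslant2$, and iterating \eqref{eq:eigen} gives
\begin{equation}\label{eq:mgf}
\E\big[e^{s(\xi_1+\dots+\xi_n)}\big]\leqslant4e^{n\Lambda(s)}.
\end{equation}
Let $\psi=\partial_s\varphi_s|_{s=0}$, a continuous function on $K$. Differentiating \eqref{eq:eigen} once at $s=0$ shows that $\E[\xi_n]=\gamma$ and that
\begin{equation}\label{eq:mart}
M_n=\xi_n-\gamma+\psi(k_n)-\psi(k_{n-1})
\end{equation}
is a martingale difference. Differentiating twice and taking expectations gives
\[
\sigma^2=\operatorname{Var}(\xi_1)+2\operatorname{Cov}(\xi_1,\psi(k_1))=\E[M_1^2].
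\]

Fix a channel, put $Z_n=e^{2\xi_n}$, and let $\nu$ and $N$ be those of $D[e^\xi]$. In this section and the next, $\vep\leqslant1$.

\begin{lem}\label{lem:X}
There is an adapted sequence $X_n=X_{n,\vep}\geqslant1$, jointly stationary with the channel, such that
\begin{equation}\label{eq:fixed}
X_n=1+\frac{Z_nX_{n-1}}{1+\vep^2X_{n-1}},\qquad X_n\leqslant 1+\sum_{j\geqslant0}Z_nZ_{n-1}\cdots Z_{n-j}.
\end{equation}
The quantity $\Ly(\vep)=\E[\log(1+\vep^2X_{1,\vep})]$ is positive and finite, and
\begin{equation}\label{eq:thouless}
\Ly(\vep)-\Ly(\vep')=\int\log\frac{x^2+\vep^2}{x^2+\vep'^2}\,\nu(\dd x).
\end{equation}
In particular $N(\vep)\leqslant2\Ly(2\vep)$ for $\vep\leqslant1/2$.
\end{lem}

\begin{proof}
Start the recursion \eqref{eq:fixed} from the value $0$ at time $-m$. The map is increasing, so the value at time $n$ increases with $m$. It is at most $1+\vep^{-2}Z_n$, and it is at most the series in \eqref{eq:fixed}. Let $X_n$ be its limit.

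Write $D=D[e^\xi]^{(n)}$. The matrix $DD^*+\vep^2$ is tridiagonal. The successive ratios of its leading principal minors are
\[
r_1=1+\vep^2,\qquad r_j=1+\vep^2+Z_j-Z_j/r_{j-1}.
\]
Thus $r_j=1+\vep^2x_j$, where $(x_j)$ solves the recursion with $x_0=0$. By stationarity and monotone convergence, $\E[\log r_j]\to\Ly(\vep)$. Hence $\frac1n\E[\log\det(DD^*+\vep^2)]\to\Ly(\vep)$. The integrand in \eqref{eq:thouless} is bounded and continuous, so \eqref{eq:thouless} follows. Finally, $\Ly(2\vep)-\Ly(\vep)\geqslant N(\vep)\log(5/2)$.
\end{proof}

Up to a rescaling of $Z$ and $\vep$, the variable $X_n-1$ solves the fixed point equation of \cite{Havret}. On a logarithmic scale it is a random walk confined between two soft walls. Set
\[
w_n=\log\frac{X_n}{1+\vep^2X_n},\qquad y_n=\log(X_n-1),\qquad y'_n=2\Gamma-y_n ,
\]
\[
p_n=\log(1+e^{-y_n}),\qquad q_n=\log(1+\vep^2X_n)=\log(1+\vep^2+e^{-y'_n}).
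\]
Equation \eqref{eq:fixed} becomes
\begin{equation}\label{eq:walk}
y_n=w_{n-1}+2\xi_n,\qquad w_n=y_n+p_n-q_n,\qquad -1\leqslant w_n\leqslant2\Gamma .
\end{equation}
So $p_n$ and $q_n$ are the pushes received from the walls at $0$ and $2\Gamma$. We omit the index when all variables are taken at the same time. Taking expectations in \eqref{eq:walk} gives the first moment identity
\begin{equation}\label{eq:first}
\E[q]=\Ly(\vep),\qquad \E[p]=\Ly(\vep)-2\gamma .
\end{equation}
Since $e^{-w}=\vep^2+(1+e^{y})^{-1}$, we also have
\begin{equation}\label{eq:elementary}
\max(|w|,p)\leqslant|y|+1,\qquad \max(|2\Gamma-w|,q)\leqslant|y'|+2 .
\end{equation}

The next lemma says that each push occurs close to its wall.

\begin{lem}\label{lem:walls}
There are $\kappa,C_1>0$ such that
\[
\E\big[p\,e^{\kappa(1+|y|)}\big]\leqslant C_1,\qquad \E\big[q\,e^{\kappa(1+|y'|)}\big]\leqslant C_1 .
\]
They do not depend on $\vep$, and they can be chosen uniformly for the channels $\xi+b$ with $|b|\leqslant1$. Consequently
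\begin{equation}\label{eq:jensen1}
\E[p(1+|y|)]\leqslant\frac{\E[p]}{\kappa}\log\frac{C_1}{\E[p]},
\end{equation}
and, for any random variable $\theta$ with $|\theta|\leqslant\eta(1+|y|)$ and $\eta\leqslant\kappa$,
\begin{equation}\label{eq:jensen2}
\left|\log\frac{\E[p\,e^{\theta}]}{\E[p]}\right|\leqslant\frac\eta\kappa\log\frac{C_1}{\E[p]}.
\end{equation}
The same inequalities hold with $(q,y')$ in place of $(p,y)$.
\end{lem}

\begin{proof}
Take $\kappa=\min(1,s_0/4)$. By \eqref{eq:walk}, $-1-2|\xi|\leqslant y\leqslant2\Gamma+2|\xi|$.

If $y\geqslant0$, then $pe^{\kappa y}\leqslant1$. If $y<0$, then $p$ and $|y|$ are at most $2+2|\xi|$. This gives the first bound.

If $y'\geqslant0$, then $q\leqslant\vep^2+e^{-y'}$ and $y'\leqslant2\Gamma+1+2|\xi|$. Hence $qe^{\kappa y'}\leqslant1+e^{\kappa(1+2|\xi|)}$. If $y'<0$, then $q$ and $|y'|$ are at most $2+2|\xi|$. This gives the second bound.

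Now work under the probability measure with density $p/\E[p]$, and apply Jensen's inequality to the variable $e^{\kappa(1+|y|)}$. The function $\log x$ gives \eqref{eq:jensen1}. The functions $x^{\eta/\kappa}$ and $x^{-\eta/\kappa}$ give the two sides of \eqref{eq:jensen2}.
\end{proof}

\section{Moment identities and limiting behaviour of one channel}\label{sec:moments}

Here is the result of this section.

\begin{prop}\label{prop:channel}
Let $\xi$ be a channel with drift $\gamma$ and variance $\sigma^2$.
\begin{enumerate}
\item If $\gamma\neq0$, or if $\gamma=\sigma=0$, then $N_{D[e^\xi]}(\vep)\leqslant C\vep^a$ for some $a,C>0$. When $\gamma\neq0$, the bound holds uniformly for the channels $\xi+b$ with $|b|$ small.
\item If $\gamma=0$ and $\sigma>0$, then $N=N_{D[e^{\xi+b}]}$ satisfies \eqref{eq:crossover} and \eqref{eq:griffiths}.
\end{enumerate}
\end{prop}

We first identify $\Ly$. Let $\xi$ have drift zero, let $b\leqslant0$, and let $\Ly=\Ly(\vep)$ be associated with $\xi+b$. Put
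\[
\ell=\log(eC_1/\Ly)\geqslant1 .
\]
If $\sigma>0$ and $b<0$ is small, the equation $\Lambda(\alpha)+b\alpha=0$ has a positive solution
\begin{equation}\label{eq:alpha}
\alpha=\frac{2|b|}{\sigma^2}+O(b^2).
\end{equation}
For iid coefficients this equation reads $\E[Z^{\alpha/2}]=1$, which defines the threshold in \cite{Havret}.

\begin{lem}\label{lem:moments}
There is $C$, independent of $\vep$ and $b$, such that the following holds.
\begin{enumerate}
\item If $b=0$, then $|\sigma^2-\Gamma\Ly|\leqslant C\Ly\ell$.
\item If $\sigma>0$ and $b<0$ is small, then $\big|\log(1+2|b|/\Ly)-\alpha\Gamma\big|\leqslant C\alpha\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=0$ and write $\psi_n=\psi(k_n)$. By \eqref{eq:mart} and \eqref{eq:walk},
\[
y_n+2\psi_n=(w_{n-1}+2\psi_{n-1})+2M_n .
\]
The two terms on the right are orthogonal. By stationarity,
\[
4\sigma^2=\E[(y+2\psi)^2]-\E[(w+2\psi)^2]=\E\big[(q-p)(y+w+4\psi)\big].
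\]
Since $\E[q]=\Ly$, this is
\[
4\sigma^2-4\Gamma\Ly=\E\big[q\,(y+w-4\Gamma+4\psi)\big]-\E\big[p\,(y+w+4\psi)\big].
\]
By \eqref{eq:elementary}, the two expressions in parentheses are $O(1+|y'|)$ and $O(1+|y|)$. Item~1 follows from \eqref{eq:jensen1} and $\E[p]=\Ly$.

Now let $b<0$. Put $t=\alpha/2$ and $\varphi=\varphi_\alpha(k_n)$, so that $|\log\varphi|\leqslant C\alpha$. Here $y_n=w_{n-1}+2(\xi_n+b)$. Equation \eqref{eq:eigen} at $s=\alpha$ and stationarity give $\E[\varphi e^{ty}]=\E[\varphi e^{tw}]$. Subtract this from $\E[\varphi e^{t(y+p)}]=\E[\varphi e^{t(w+q)}]$ to get
\[
\E\big[\varphi\,e^{ty}(e^{tp}-1)\big]=\E\big[\varphi\,e^{tw}(e^{tq}-1)\big].
\]
Divide by $t$, and use \eqref{eq:elementary} together with $1\leqslant(e^x-1)/x\leqslant e^x$ for $x>0$. The identity takes the form
\[
\E[p\,e^{\theta}]=e^{\alpha\Gamma}\,\E[q\,e^{\theta'}],\qquad|\theta|\leqslant C\alpha(1+|y|),\quad|\theta'|\leqslant C\alpha(1+|y'|).
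\]
Apply \eqref{eq:jensen2} to both sides. By \eqref{eq:first}, $\E[q]=\Ly$ and $\E[p]=\Ly+2|b|\geqslant\Ly$. This gives item~2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:channel}]
By Lemma~\ref{lem:reduce}(2) and Lemma~\ref{lem:stable}, we may change the sign of the channel. So it suffices to treat non-positive drifts.

\smallskip
\emph{Power bounds.} If $\gamma<0$, choose a small $s\in(0,1)$ with $\Lambda(2s)<0$. By \eqref{eq:mgf} and the domination in \eqref{eq:fixed},
\[
\E[X_1^s]\leqslant 4\sum_{j\geqslant0}e^{j\Lambda(2s)}<\infty .
\]
Since $\log(1+x)\leqslant x^s/s$, we get $\Ly(\vep)\leqslant C\vep^{2s}$. This is stable under a small change of drift. If $\gamma=\sigma=0$, Lemma~\ref{lem:moments} gives $\Gamma\leqslant C\ell$, so $\Ly$ is again at most a power of $\vep$. In both cases Lemma~\ref{lem:X} gives item~1.

\smallskip
\emph{Proof of \eqref{eq:crossover}.} Let $-x/\Gamma\leqslant b\leqslant0$ with $\Gamma$ large, so that $\alpha\Gamma$ is bounded. Define
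\[
f(\Gamma)=\frac{2|b|}{e^{\alpha\Gamma}-1}\quad\text{if }b<0,\qquad f(\Gamma)=\frac{\sigma^2}\Gamma\quad\text{and}\quad\alpha=0\quad\text{if }b=0 .
\]
Define $\Gamma_*>0$ by $\Ly(\vep)=f(\Gamma_*)$. In both cases, Lemma~\ref{lem:moments} says that $|\Gamma_*-\Gamma|\leqslant C\ell$. Since $f(\Gamma_*)\geqslant c\,\Gamma_*^{-1}e^{-\alpha\Gamma_*}$,
\[
\ell\leqslant C+\log(\Gamma+C\ell)+\alpha\Gamma+C\alpha\ell .
\]
As $\alpha$ is small, this forces $\ell=O(\log\Gamma)$. In this range $f'=O(\Gamma^{-2})$ and $f''=O(\Gamma^{-3})$. Therefore
\begin{equation}\label{eq:Lasympt}
\Ly(e^{-\Gamma})=f(\Gamma)+O(\Gamma^{-2}\log\Gamma).
\end{equation}
Since $x$ is arbitrary, \eqref{eq:Lasympt} also holds, for the same $b$, on the whole interval $[\Gamma/2,2\Gamma]$.

By \eqref{eq:thouless}, the derivative of $\Gamma\mapsto\Ly(e^{-\Gamma})$ is $-2J(\Gamma)$, where
\[
J(\Gamma)=\int\frac{\vep^2}{u^2+\vep^2}\,\nu(\dd u)
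\]
is non-increasing in $\Gamma$. So $2J(\Gamma)$ lies between the absolute values of the difference quotients of $\Ly$ over $[\Gamma,\Gamma+h]$ and $[\Gamma-h,\Gamma]$. With $h=\sqrt{\Gamma\log\Gamma}$, \eqref{eq:Lasympt} gives
\[
J(\Gamma)=\tfrac12|f'(\Gamma)|+O\Big(\frac h{\Gamma^3}+\frac{\log\Gamma}{h\Gamma^2}\Big)=\Phi_\sigma(b,\Gamma)\big(1+O(\omega(\Gamma))\big).
\]
For $b<0$, the last step uses $\frac12|f'(\Gamma)|=|b|\alpha/(4\sinh^2(\alpha\Gamma/2))$ and \eqref{eq:alpha}. Finally, $\nu$ is a probability measure, so
\[
J(\Gamma+2\log\Gamma)-\Gamma^{-4}\leqslant N(\vep)\leqslant(1+\Gamma^{-4})\,J(\Gamma-2\log\Gamma).
\]
This proves \eqref{eq:crossover}.

\smallskip
\emph{Proof of \eqref{eq:griffiths}.} Fix a small $b<0$. We know that $\Ly\to0$ as $\vep\to0$. Thus $\log(1+2|b|/\Ly)-\ell$ stays bounded, and Lemma~\ref{lem:moments} gives, for small $\vep$,
\[
\vep^{a_+}\leqslant\Ly(\vep)\leqslant\vep^{a_-},\qquad a_\pm=\alpha\pm C\alpha^2 .
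\]
By Lemma~\ref{lem:X}, $N(\vep)\leqslant2(2\vep)^{a_-}$. For the lower bound put $\vep_1=\vep^{1+a_+}$. As $2a_->a_+$, we have $\Ly(\vep_1)-\Ly(\vep_1^2)\geqslant\frac12\vep_1^{a_+}$ for small $\vep$. Splitting the integral \eqref{eq:thouless} at $\vep$ gives
\[
\tfrac12\,\vep^{a_+(1+a_+)}\leqslant2N(\vep)\log(1/\vep_1)+\vep^{2a_+}.
\]
The last term is negligible because $a_+<1$. Together with \eqref{eq:alpha}, the two bounds prove \eqref{eq:griffiths}.
\end{proof}

\section{Decoupling of the channels}\label{sec:decouple}

In Sections~\ref{sec:diag} and~\ref{sec:var}, $(T_n)$ is a completely reducible iid sequence in $\mathrm{GL}_d(\R)$ satisfying Assumptions~\ref{hyp}.

\subsection{Diagonalization}\label{sec:diag}

Let $G$ be the Zariski closure of the semigroup generated by the support of $T_1$. It is a real reductive group, possibly disconnected. By Mostow's theorem \cite{Mostow}, after a constant change of basis $G$ is stable under transposition. It then has an Iwasawa decomposition $G=K\exp(\mathfrak a)\,U$. Here $K=G\cap O(d)$, the space $\mathfrak a$ may be taken to consist of diagonal matrices, and the Lie algebra of the unipotent group $U$ is the sum of the positive root spaces. For $g\in G$ and $k\in K$, write
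\[
gk=(g\cdot k)\,e^{h(g,k)}\,u(g,k),\qquad g\cdot k\in K,\quad h(g,k)\in\mathfrak a,\quad u(g,k)\in U .
\]
This defines a continuous action of $G$ on $K$ and a continuous cocycle $h$, the Iwasawa cocycle.

We use the following result, which goes back to Le Page, Guivarc'h--Raugi and Goldsheid--Margulis. In this generality it is in Benoist and Quint \cite{BQ}. Item~1 is the perturbation theory of the transfer operator in their Chapter~11, applied to the flag variety in Chapter~13. Item~2 is the regularity of the Lyapunov vector in their Chapter~10. The cocycle $h$ factors through the flag variety, which is a quotient of $K$, and we lift the eigenfunctions to $K$.

\begin{prop}[\cite{BQ}]\label{prop:BQ}
\begin{enumerate}
\item On a neighbourhood of $0$ in $\mathfrak a^*$ there are analytic maps $\chi\mapsto\lambda_\chi>0$ and $\chi\mapsto\varphi_\chi\in C(K)$, with $\lambda_0=1$ and $\varphi_0=1$, such that for all $k\in K$,
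\[
\E\big[e^{\chi(h(T_1,k))}\varphi_\chi(T_1\cdot k)\big]=\lambda_\chi\,\varphi_\chi(k).
\]
\item Every positive root is strictly positive on the Lyapunov vector $\bar h\in\mathfrak a$, which is the differential of $\log\lambda_\chi$ at $\chi=0$.
\end{enumerate}
\end{prop}

Order the basis so that the diagonal entries $\gamma_1,\dots,\gamma_d$ of $\bar h$ are non-increasing. Lemma~\ref{lem:variance} will confirm that they are the Lyapunov exponents. An element of a positive root space moves a weight space to one whose weight is larger by that root. Item~2 therefore implies that, for $u\in U$,
\begin{equation}\label{eq:strict}
(u-I)_{ij}=0\qquad\text{unless }\gamma_i>\gamma_j .
\end{equation}
In particular, two directions with the same exponent are not coupled. This is where complete reducibility is used.

Since $K$ is compact, the Markov chain $k_n=T_n\cdot k_{n-1}$ has a stationary law $\pi$. We take the corresponding two-sided stationary process, and let $\F_n$ be generated by $(T_j,k_j)_{j\leqslant n}$. Then
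\begin{equation}\label{eq:QR}
k_n^{-1}T_nk_{n-1}=\Delta_nu_n,\qquad\Delta_n=\operatorname{diag}(e^{\xi^1_n},\dots,e^{\xi^d_n}),\qquad u_n\in U .
\end{equation}
The matrix $\Delta_nu_n$ is upper triangular. Hence $\|\Delta_n^{\pm1}\|\leqslant\|T_n^{\pm1}\|$ and $\|u_n\|\leqslant\|T_n\|\|T_n^{-1}\|$. By Proposition~\ref{prop:BQ}, each $\xi^i$ is a channel with drift $\gamma_i$, and each $\xi^i-\xi^j$ is a channel with drift $\gamma_i-\gamma_j$. Let $\sigma_i^2$ be the variance of $\xi^i$.

\begin{lem}\label{lem:diag}
There are invertible matrices $C_n$, jointly stationary with the above process, such that $\|C_0^{\pm1}\|$ has a finite moment of some positive order and
\begin{equation}\label{eq:conj}
T_n=C_n^{-1}\Delta_nC_{n-1}.
\end{equation}
Consequently, with constants independent of $b\in\R$,
\begin{equation}\label{eq:split}
D[e^bT]\approx\bigoplus_{i=1}^dD[e^{\xi^i+b}].
\end{equation}
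\end{lem}

\begin{proof}
For $n>m$ put
\[
Y_{m,n}=(\Delta_{n-1}\cdots\Delta_{m+1})^{-1}(u_n-I)(\Delta_{n-1}\cdots\Delta_{m+1}).
\]
By \eqref{eq:strict}, the entry $(i,j)$ of $Y_{m,n}$ vanishes unless $\gamma_i>\gamma_j$. In that case it equals
\[
(u_n)_{ij}\exp\Big(-\sum_{m<l<n}(\xi^i_l-\xi^j_l)\Big).
\]
The Cauchy--Schwarz inequality and \eqref{eq:mgf} give $\E[\|Y_{m,n}\|^s]\leqslant Ce^{-c(n-m)}$ for some small $s\in(0,1)$. So the perpetuity $R_m=\sum_{n>m}\|Y_{m,n}\|$ has a finite moment of order $s$, and the product
\[
U_m=\lim_{n\to\infty}(I+Y_{m,n})\cdots(I+Y_{m,m+1})
\]
converges almost surely.

Any product of $d$ strictly upper triangular matrices vanishes. Therefore
\[
\|U_m\|\leqslant\sum_{j<d}R_m^j,\qquad U_m^{-1}=\sum_{j<d}(I-U_m)^j ,
\]
and $\|U_m^{\pm1}\|$ has a finite moment of some positive order.

We have $Y_{m-1,m}=u_m-I$, and $Y_{m-1,n}=\Delta_m^{-1}Y_{m,n}\Delta_m$ for $n>m$. This gives $U_{m-1}=\Delta_m^{-1}U_m\Delta_mu_m$, that is, $\Delta_mu_m=U_m^{-1}\Delta_mU_{m-1}$. By \eqref{eq:QR}, the matrices $C_m=U_mk_m^{-1}$ satisfy \eqref{eq:conj}.

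Finally, multiplication by $(C_n)$ is tame, and it conjugates $D[e^bT]$ to $D[e^b\Delta]$ for every $b$. So \eqref{eq:split} follows from Lemma~\ref{lem:count}.
\end{proof}

\subsection{Identification of the constant}\label{sec:var}

Let $I_0=\{i:\gamma_i=0\}$.

\begin{lem}\label{lem:variance}
\begin{enumerate}
\item The $\gamma_i$ are the Lyapunov exponents of $T$. The limit \eqref{eq:Sigma} exists and equals $\sum_{i\in I_0}\sigma_i^2$.
\item If, for every $n$, the singular values $s_j(T_n\cdots T_1)$, $j\in I_0$, are almost surely equal, then the $\sigma_i$, $i\in I_0$, are equal.
\item If $\sigma_i=0$ for some $i\in I_0$, then every product of matrices in the support of $T_1$ has an eigenvalue of modulus one.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Xi^i_n=\xi^i_1+\dots+\xi^i_n$, and let $\hat\Xi^1_n\geqslant\dots\geqslant\hat\Xi^d_n$ be the same numbers in decreasing order. By \eqref{eq:conj},
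\[
T_n\cdots T_1=C_n^{-1}\operatorname{diag}(e^{\Xi^i_n})\,C_0 .
\]
So $\log s_j(T_n\cdots T_1)-\hat\Xi^j_n$ is bounded in $L^2$, uniformly in $n$. By \eqref{eq:mart}, $\|\Xi^i_n-n\gamma_i\|_{L^2}=\sigma_i\sqrt n+O(1)$. This identifies the Lyapunov exponents.

By \eqref{eq:mgf} and Chernoff's bound, $(\hat\Xi^j_n)_{j\in I_0}$ is a permutation of $(\Xi^i_n)_{i\in I_0}$ outside an event of probability $O(e^{-cn})$. Since $\|\Xi^i_n\|_{L^4}=O(n)$, that event contributes $o(1)$ to all $L^2$ norms. Item~1 follows. Under the hypothesis of item~2, the differences $\Xi^i_n-\Xi^j_n$ with $i,j\in I_0$ are bounded in $L^2$, so $\sigma_i=\sigma_j$.

For item~3, the martingale differences \eqref{eq:mart} of $\xi^i$ vanish. By continuity,
\[
h(g,k)_{ii}=\psi(k)-\psi(g\cdot k)
\]
for all $g$ in the support of $T_1$ and all $k$ in the support of $\pi$. The support of $\pi$ is invariant under these $g$, so the identity extends to their products. Fix such a product $g$ and such a $k$. Then $h(g^m,k)_{ii}$ is bounded in $m$. But its exponential is the ratio
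\[
\frac{\|g^mv_1\wedge\dots\wedge g^mv_i\|}{\|g^mv_1\wedge\dots\wedge g^mv_{i-1}\|},
\]
where $v_1,\dots,v_d$ are the columns of $k$.

The growth rate of the volume of a subspace under $g^m$ is a sum of logarithms of moduli of eigenvalues of $g$. Their multiplicities are the dimensions of the graded pieces of the subspace, for the filtration of $\R^d$ by growth rates. Adding one vector raises exactly one of these dimensions by one. So the above ratio grows at rate $\log|z|$ for some eigenvalue $z$ of $g$, and necessarily $|z|=1$.
\end{proof}

\subsection{Proof of Theorems~\ref{th:wire}, \ref{th:chiral} and~\ref{th:general}}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Suppose first that $T$ is completely reducible, and use \eqref{eq:split} with $b=0$. By Proposition~\ref{prop:channel}, a channel with $\gamma_i=0$ and $\sigma_i>0$ contributes
\[
\frac{\sigma_i^2}{2\Gamma^2}\big(1+O(\omega(\Gamma))\big),
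\]
and every other channel contributes $O(\vep^a)$. Lemmas~\ref{lem:stable} and~\ref{lem:variance} give items~1 and~2, including \eqref{eq:main}.

For general $T$, a constant change of basis makes $T$ block triangular. Apply the first case to $T^{\sms}$, and use Lemma~\ref{lem:reduce}(3). Replacing $\vep$ by $\vep^m$ only multiplies $\Gamma$ by $m$, so we obtain the power bound when $\Sigma^2=0$ and the two-sided bound when $\Sigma^2>0$.

A product of the $T_n$ has the same eigenvalues as its block diagonal part. So item~3 follows from Lemma~\ref{lem:variance}(3) applied to $T^{\sms}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wire}]
The matrices \eqref{eq:T} have inverses
\[
T_n^{-1}=\begin{pmatrix}0&B_n^*\\-B_n^{-1}&-B_n^{-1}V_n\end{pmatrix},
\]
so they satisfy Assumptions~\ref{hyp} with $\delta/2$. We have $H\oplus I\approx D[T]$ by Lemma~\ref{lem:reduce}, and $N_{H\oplus I}=N_H$ on $[0,1)$. The result follows from Theorem~\ref{th:general} and Lemma~\ref{lem:stable}.
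\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:chiral}]
Put $T'=e^{-\gamma}T$. Then $D_\mu=A\,D[e^bT']$, and multiplication by $(A_n)$ is tame. Apply \eqref{eq:split} to $T'$, viewed as a real sequence.

Since $\gamma$ is simple over $\K$, exactly $\dim_\R\K$ channels have drift zero, and the corresponding real singular values coincide. By Lemma~\ref{lem:variance}, each of these channels has variance $\sigma^2$. They satisfy \eqref{eq:crossover} and \eqref{eq:griffiths} by Proposition~\ref{prop:channel}. The remaining channels contribute $O(\vep^a)$, uniformly for small $b$. We conclude with Lemma~\ref{lem:stable}, and divide by $\dim_\R\K$.
\end{proof}

\appendix
\section{Application to the even--odd effect and to Majorana wires}\label{app}

We return to the chiral wire \eqref{eq:chiral}, with $T_n=A_n^{-1}B_n$.

\begin{corol}
Suppose that the support of $T_1$ has non-empty interior in $\mathrm{GL}_W(\K)$. Then $\gamma_1>\dots>\gamma_W$, and Theorem~\ref{th:chiral} applies at each of the $W$ points $\mu=-\gamma_j$. At every other value of $\mu$, one has $N_\mu(\vep)=O(\vep^a)$ for some $a>0$.

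If in addition $(A_1,B_1)$ and $(B_1,A_1)$ have the same law, then
\[
N_0(\vep)\sim\frac{\sigma^2}{2\Gamma^2}\ \text{ with }\sigma>0\quad\text{if $W$ is odd},\qquad N_0(\vep)=O(\vep^a)\quad\text{if $W$ is even}.
\]
\end{corol}

\begin{proof}
Here $G=\mathrm{GL}_W(\K)$, which acts irreducibly. The roots are the differences of diagonal entries, so the exponents are simple by Proposition~\ref{prop:BQ}(2). An open set contains a matrix with no eigenvalue of modulus $e^{\gamma_j}$. Hence $\Sigma^2(e^{-\gamma_j}T)>0$, by item~3 of Theorem~\ref{th:general}. At the other values of $\mu$, no exponent of $e^\mu T$ vanishes, and item~1 applies.

Under the symmetry assumption, $T_1^{-1}$ has the law of $T_1$. So $(T_n\cdots T_1)^{-1}$ has the law of $T_n\cdots T_1$, and $\gamma_j=-\gamma_{W+1-j}$. As the exponents are distinct, one of them vanishes if and only if $W$ is odd.
\end{proof}

\paragraph{Gaussian hopping.}
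Let $A_n$ and $B_n$ be independent real matrices with standard Gaussian entries. By orthogonal invariance, the variables $\xi^j_n$ in \eqref{eq:QR} are independent in $n$. They have the law of $\log(\chi_{W-j+1}/\chi'_j)$, where $\chi$ and $\chi'$ are independent chi variables with the indicated degrees of freedom. For odd $W$ we obtain
\[
N_0(\vep)\sim\frac{\psi_1\big((W+1)/4\big)}{4\,\Gamma^2},
\]
where $\psi_1$ is the trigamma function.

\paragraph{Majorana wires.}
In class D one has $V_n=iV'_n$ and $B_n=iB'_n$, with $V'_n$ and $B'_n$ real and $V'_n$ antisymmetric. Conjugation by $\operatorname{diag}(I,iI)$ turns \eqref{eq:T} into
\[
\begin{pmatrix}V'_n(B_n'^{\,*})^{-1}&B'_n\\(B_n'^{\,*})^{-1}&0\end{pmatrix},
\]
which preserves the quadratic form $(x,x')\mapsto x\cdot x'$. The exponents therefore come in opposite pairs, and a transition is a point where $\gamma_W=\gamma_{W+1}=0$. Suppose that these matrices act irreducibly and that some periodic realization has a gap at zero. Then Theorem~\ref{th:wire} gives \eqref{eq:main} with $\Sigma^2>0$ at every transition, although there is no chiral symmetry. The theorem applies to class DIII in the same way, since it makes no reference to the symmetry class.

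\end{document}
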